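# The dimension of divergent trajectories for arbitrary diagonal flows on products of spaces of lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Hausdorff dimension, in the Riemannian metric, of the sets of divergent, essentially divergent and δ-escaping trajectories of every one-parameter diagonal flow on a product of spaces $\mathrm{SL}_d(\mathbb R)/\mathrm{SL}_d(\mathbb Z)$. An, Guan, Marnat and Shi treated flows with exactly two eigenvalues in each factor. Our formula is new already for a single factor.

## 1. Introduction

Let $X=X_1\times\dots\times X_s$, where $s\ge1$ and $X_k=\mathrm{SL}_{d_k}(\mathbb R)/\mathrm{SL}_{d_k}(\mathbb Z)$. Let $g_t$ act on $X_k$ by a nontrivial flow $\mathrm{diag}(e^{\eta_{k,1}t},\dots,e^{\eta_{k,d_k}t})$ of determinant one. We write $\dim$ for Hausdorff dimension in the metric induced by a right-invariant Riemannian metric.

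Let $D$ be the set of points whose forward trajectory diverges. For $0<\delta\le1$, let $D_\delta$ be the set of $x$ such that, for every compact $K$, the set $\{t\ge0:g_tx\notin K\}$ has lower density at least $\delta$. Thus $D\subset D_1$. For $s\ge2$, the *essential* parts $D^e\subset D$ and $D^e_\delta\subset D_\delta$ consist of the points that lose the respective property whenever one factor is deleted.

### Previous results

* For the flow $\mathrm{diag}(e^{t/m}I_m,e^{-t/n}I_n)$ with $m+n\ge3$, the codimensions of $D$ and $D_\delta$ are $\frac{mn}{m+n}$ and $\delta\frac{mn}{m+n}$ [C2, CC, KKLM, DFSU].
* An, Guan, Marnat and Shi [AGMS], extending Cheung [C1], treated products of these flows run at arbitrary speeds. They found codimension $\delta\min_k\frac{m_kn_k}{m_k+n_k}$ for $D_\delta$ and $D_\delta^e$, and the same with $\delta=1$ for $D$ and $D^e$. For cone actions on products see [GW].
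* Weighted singular vectors in $\mathbb R^m$ with largest weight $a_1$ have dimension $m-1/(1+a_1)$. This is due to Liao–Shi–Solan–Tamam [LSST] for $m=2$, and to Kim–Park [KP] and Yang–Zhu [YZ] in general. Mirzadeh [Mi] found the corresponding escape spectra. These results concern flows with a single contracting, or a single expanding, coordinate. For weighted matrices, upper bounds appear in [AG].
* For general flows, Guan–Shi [GS] proved that the codimension is positive. For $s=1$, Solan [S] computed the dimension in a metric adapted to the flow and deduced bounds in the Riemannian metric. Mor [Mo] bounded the entropy in the cusp. The exact Riemannian dimension was left open; see the discussion in [YZ, §1].

### New results

Let $\mathcal S$ be a finite multiset of positive numbers $\rho_1\ge\rho_2\ge\cdots$. For $\rho_1+\dots+\rho_l\le\delta\le\rho_1+\dots+\rho_{l+1}$, where $l\ge0$, put
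$$\kappa_{\mathcal S}(\delta)=l+\frac{\delta-\rho_1-\dots-\rho_l}{\rho_{l+1}}.$$
One checks directly that
$$\begin{aligned}\kappa_{\mathcal S}(\delta)&=\min\Big\{\sum x_\rho:\ 0\le x_\rho\le1,\ \sum\rho x_\rho=\delta\Big\}\\&=\max_{\sigma>0}\Big(\sigma\delta-\sum_\rho(\sigma\rho-1)^+\Big)=\int_0^\infty\Big(\delta-\sum_{\sigma\rho\ge1}\rho\Big)^+d\sigma.\end{aligned}\tag{1}$$

Let $\Xi_k$ be the sum of the positive $\eta_{k,p}$. Let $\mathcal R_k$ be the multiset of the numbers $(\eta_{k,p}-\eta_{k,q})/\Xi_k$ over all pairs with $\eta_{k,p}>\eta_{k,q}$. Put $\mathcal R=\bigsqcup_k\mathcal R_k$ and $\kappa=\kappa_{\mathcal R}$.

**Theorem 1.** *Suppose $X\ne\mathrm{SL}_2(\mathbb R)/\mathrm{SL}_2(\mathbb Z)$. For every flow as above and every $0<\delta\le1$,*
$$\dim D=\dim X-\kappa(1),\qquad \dim D_\delta=\dim X-\kappa(\delta).$$
*If $s\ge2$, the same formulas hold for $D^e$ and $D^e_\delta$. All the formulas hold in every nonempty open subset of $X$. If the $\Xi_k$ are equal, in particular if $s=1$, they also hold for packing dimension.*

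In the setting of [AGMS], $\mathcal R_k$ consists of $m_kn_k$ copies of $\frac{m_k+n_k}{m_kn_k}$, and we recover their main theorem. In general the codimension is neither linear in $\delta$ nor a minimum over the factors. For example, $\eta=(4,3,3,-3,-3,-4)$ gives $\kappa(1)=9/7$, while the product of two copies gives $\kappa(1)=5/4$. In this product the essentially divergent points have strictly larger dimension than the other divergent points.

For one factor we reorder the coordinates and rescale time so that $\Xi=1$:
$$g_t=\mathrm{diag}(e^{a_1t},\dots,e^{a_mt},e^{-b_1t},\dots,e^{-b_nt}),\tag{2}$$
where $a_1\ge\dots\ge a_m\ge0$, $b_1\ge\dots\ge b_n>0$ and $\sum a_r=\sum b_j=1$. Put $d=m+n$ and $\lambda_{rj}=a_r+b_j$, so that $\sum\lambda_{rj}=d$. For $\theta\in M_{m\times n}(\mathbb R)$ let $u_\theta(x,y)=(x+\theta y,y)$.

**Theorem 2.** *Suppose all $a_r>0$ and $d\ge3$. For every unimodular lattice $\Lambda$,*
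$$\dim\{\theta:g_tu_\theta\Lambda\text{ diverges}\}\ge mn-\kappa_{\{\lambda_{rj}\}}(1).$$

For $\Lambda=\mathbb Z^d$ this extends the lower bounds of [KP] and [DFSU] to all weighted singular matrices. We do not prove a matching upper bound on that particular orbit.

**Method.** The upper bound adapts the height functions of [EMM, BQ, KKLM] and the comparison of speeds in [AGMS]. The main new step is the lower bound. We construct a chain of short vectors while prescribing how its cost is shared among the rows of $\theta$. A determinant estimate then shows that each row pays in its fastest coordinates first. Controlling a diagonally rescaled lattice is an idea from [LSST], and quantitative nondivergence on thin parameter sets is also used in [Mi]. Letting the factors take turns in the cusp comes from [C1, AGMS].

## 2. The upper bound

Let $\tau_K(x,t)$ be the measure of $\{t'\in[0,t]:g_{t'}x\notin K\}$. The next lemma is a finite-time version of the entropy loss found in [S, Mo].

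**Lemma 3.** *For the flow (2) and $0<\varepsilon<1$, there is a compact set $K$ such that, for every compact $\Omega$,*
$$\int_\Omega e^{(1-\varepsilon)\tau_K(x,t)}\,dx\ll_{\Omega,\varepsilon}e^{\varepsilon t}.$$

*Proof.* Let $H$ be the expanding horospherical subgroup, and let $u$ be uniformly distributed in a compact identity neighbourhood $B\subset H$. Put $\gamma_l=\min(l/m,(d-l)/n)$, a concave function of $l$.

**Step 1: contraction.** We claim that for decomposable $w\in\bigwedge^l\mathbb R^d$ with $0<l<d$, and for $\chi=(1-\varepsilon)/\gamma_l$,
$$\mathbb E\|g_tuw\|^{-\chi}\ll e^{-(1-\varepsilon)t}\|w\|^{-\chi}.\tag{3}$$

Let $P$ be the nonexpanding parabolic subgroup, and write $u=pk$ with $p\in P$ and $k\in\mathrm{SO}(d)$. Then $p$ is bounded, so $\|g_tuw\|\asymp\|g_tkw\|$. Since $H$ embeds openly in $P\backslash \mathrm{SL}_d(\mathbb R)$, it suffices to prove (3) with a Haar-random $k$ in place of $u$. By Hodge duality we may assume $l\le m$.

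Let $Z$ be a standard Gaussian $d\times l$ matrix and $w_Z$ the wedge of its columns. The direction of $w_Z$ is uniform and independent of its norm, so it suffices to bound $\mathbb E\|g_tw_Z\|^{-\chi}$. Let $I$ run over the $m$ cyclic intervals of length $l$ in $\{1,\dots,m\}$. The geometric mean of the corresponding coordinates gives
$$\|g_tw_Z\|\ge e^{lt/m}\prod_I|\det Z_I|^{1/m}.$$
The rows of $Z$ are independent, and each of the first $m$ occurs in exactly $l$ intervals. Finner's generalized Hölder inequality [F] gives
$$\mathbb E\prod_I|\det Z_I|^{-(1-\varepsilon)/l}\le\prod_I\big(\mathbb E|\det Z_I|^{-(1-\varepsilon)}\big)^{1/l}.$$
This is finite because $|\det Z_I|$ is a product of independent chi variables. This proves (3).

**Step 2: a height function.** For a rational subspace $W$ of the lattice $x$, of dimension $0<l<d$ and covolume $\|W\|$, put
$$\phi(W)=\big(c^{l(d-l)}/\|W\|\big)^{1/\gamma_l}.$$
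Then $F(x)=\max_W\phi(W)$ is continuous and proper. Given $T$, choose $M>1$ so that elements of $g_TB$ change each $\phi(W)$ by a factor at most $M$. Take $0<c<M^{-2}$.

If $F(x)\ge1$, at most one $W$ of each dimension has $\phi(W)\ge M^{-2}F(x)$. Indeed, suppose $W\ne W'$ both do, and $\dim(W\cap W')=l-j$. The inequality $\|W\cap W'\|\|W+W'\|\le\|W\|\|W'\|$ gives
$$c^{-2j^2}F^{-\gamma_{l-j}-\gamma_{l+j}}\le M^4F^{-2\gamma_l}.$$
By concavity $c^{-2}\le M^4$, a contradiction.

Only these subspaces can realize $F(g_Tux)$. Hence (3) gives, for all $x$,
$$\mathbb EF(g_Tux)^{1-\varepsilon}\le Ce^{-(1-\varepsilon)T}F(x)^{1-\varepsilon}+M,$$
with $C$ independent of $T$. Choose $T$ with $C+2\le e^{\varepsilon T}$. For $f=F^{1-\varepsilon}+M$ and $K_0=\{f\le Me^T\}$ we obtain
$$\mathbb Ef(g_Tux)\le e^{\varepsilon T}e^{-(1-\varepsilon)T\mathbf 1_{x\notin K_0}}f(x).$$

**Step 3: iteration.** Let $x_0=x$ and $x_{i+1}=g_Tu_{i+1}x_i$, with independent $u_i$. Then
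$$\mathbb E\exp\big((1-\varepsilon)T\,\#\{i<N:x_i\notin K_0\}\big)\le e^{\varepsilon NT}f(x).$$
Write $x_i=g_{iT}v_ix$, where $v_i\in H$ is the product of the conjugated increments. Conjugation by $g_{-T}$ contracts $H$. So the elements $g_{iT}v_Nv_i^{-1}g_{-iT}$, $0\le i\le N$, lie in a fixed compact set $B'$. With $K=\bigcup_{0\le t\le T}g_tB'K_0$,
$$\tau_K(v_Nx,NT)\le T\,\#\{i<N:x_i\notin K_0\}.$$
Integrate over $x\in B'^{-1}\Omega$ and use the invariance of Haar measure under $v_N$. ∎

**Proof of the upper bounds in Theorem 1.** Fix $\sigma$ attaining the maximum in (1) for $\mathcal R$. In each factor use the normalized flow (2), whose positive exponents form $\mathcal R_k$. Take $K_k$ from Lemma 3, and let $K_k'$ be its closed unit neighbourhood.

Let $V_N$ be the exponential of the box in the Lie algebra with side $c\min(e^{-N},e^{-\rho\sigma N})$ in each eigendirection of exponent $\rho$, where $c$ is small. If $\tau_{K_k'}(x,\sigma N)\ge\tau$, then $\tau_{K_k}(\cdot,\sigma N)\ge\tau$ on $V_Nx$. The sets $V_Nx$ are disjoint for $e^{-N}$-separated points $x$. By Lemma 3, the points of a fixed compact set with $\tau_{K_k'}(x,\sigma N)\ge\tau$ can therefore be covered by
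$$\ll\exp\Big(N\dim X_k+N\sum_{\rho\in\mathcal R_k}(\sigma\rho-1)^+-(1-\varepsilon)\tau+\varepsilon\sigma N\Big)$$
balls of radius $e^{-N}$.

Put $f_k(x,t)=\tau_{K_k'}(x_k,t)/t$ and
$$Y_N=\Big\{x:\sum_kf_k(x,\sigma N)\ge\delta-\varepsilon\Big\}.$$
Take products of the covers and sum over the $O(N^s)$ integer parts of the occupation times. In any compact set, $Y_N$ is covered by $\ll e^{N(\dim X-\kappa(\delta)+O(\varepsilon))}$ balls of radius $O(e^{-N})$.

If $x\in D_\delta$, then $\liminf_t\sum_kf_k(x,\Xi_kt)\ge\delta$. As $f_k$ is bounded,
$$\frac1L\int_0^L\big(f_k(x,\Xi_ke^v)-f_k(x,e^v)\big)\,dv\longrightarrow0.$$
Thus $\limsup_t\sum_kf_k(x,t)\ge\delta$, and $x\in Y_N$ for infinitely many integers $N$. Letting $\varepsilon\to0$ gives $\dim D_\delta\le\dim X-\kappa(\delta)$.

If the $\Xi_k$ are equal, then $x\in Y_N$ for all large $N$, which gives the packing bound. The bounds for the other sets follow by inclusion. ∎

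## 3. The construction in one factor

We work with the flow (2). Write $[m]=\{1,\dots,m\}$, $a(R)=\sum_{r\in R}a_r$, and similarly for other vectors. Let $\operatorname{sys}\Lambda$ be the length of a shortest nonzero vector of $\Lambda$.

### 3.1. Budgets

A *budget* is a vector $h\in[0,1)^m$. Its entry $h_r$ will be the entropy lost in row $r$. Put
$$|h|=\sum_rh_r,\qquad h^*=\sum_{a_r>0}h_r,\qquad \omega_{rj}=\min\{\lambda_{rj},(\lambda_{rj}+\dots+\lambda_{rn}-h_r)^+\}.$$
Then $\omega_{r1}>0$, and telescoping gives $\sum_{r,j}\omega_{rj}=d-|h|$.

A *matching* is a set of pairs $(r,j)$ with distinct rows and distinct columns. Call $h$ *admissible* if, for all $R\subset[m]$ and $\emptyset\ne J\subset[n]$ with $(R,J)\ne(\emptyset,[n])$, there is a matching $\mathcal M\subset R\times J$ with
$$1-a(R)-b(J)+\sum_{\mathcal M}\omega_{rj}>0.\tag{4}$$
This is an open condition on $h$.

**Lemma 4.** *Every budget with $|h|\le1$ and $h\ne a$ is admissible.*

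*Proof.* We use $\lambda_{rj}-\omega_{rj}\le(h_r-\sum_{j'>j}b_{j'})^+$. The case $R=\emptyset$ is clear.

Suppose $1\le|R|<|J|$. Match $R$ to the first $|R|$ elements of $J$, and let $b'\in(0,1)$ be the weight of the remaining elements. The left side of (4) is at least $1-b'-\sum_R(h_r-b')^+$. According as no, one, or several summands are nonzero, this is $1-b'$, is $1-h_r$, or is at least $1-|h|+b'$. All three are positive.

Suppose $|R|=|J|$. A perfect matching gives at least $1-h(R)\ge0$. If $h(R)=1$, then $|R|\ge2$. Matching a row with $h_r>0$ to $\min J<n$ then gives strict inequality.

Suppose $|R|>|J|$. Matching $J$ to $R'\subset R$ gives at least $1-a(R\setminus R')-h(R')$. The average of this over $R'$ is $1-(1-p)a(R)-ph(R)\ge0$, where $p=|J|/|R|\in(0,1)$. If no choice is positive, then $a(R)=h(R)=1$ and $h(R')=a(R')$ for all $R'\subset R$ of size $|J|$. This forces $h=a$. ∎

Let $\kappa_r$ be the function (1) for the multiset $\{\lambda_{r1},\dots,\lambda_{rn}\}$.

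**Proposition 5.** *Let $h\in(0,1)^m$ be admissible, $\alpha>0$ and $\beta\in\mathbb R$. For every unimodular lattice $\Lambda$ there is a probability measure $\nu$ on $M_{m\times n}(\mathbb R)$, supported in any prescribed neighbourhood of $0$, with the following properties.*

*(a) For $\theta\in\operatorname{supp}\nu$ and compact $I\subset(\beta,\beta+h^*)$, we have $\operatorname{sys}(g_{\alpha v^3}u_\theta\Lambda)\to0$ as $v\to\infty$ in $I+\mathbb Z$.*

*(b) Every coordinate box with sides $e^{-\lambda_{rj}t}$ has measure at most $e^{-(d-|h|)t+o(t)}$.*

*(c) Every ball of radius $e^{-t}$ has measure at most $\exp\big(-(mn-\sum_r\kappa_r(h_r))t+o(t)\big)$.*

We use the following form of quantitative nondivergence.

**(QN)** *There is $c_0=c_0(d)\in(0,1)$ with this property. Let $g:\mathbb R^N\to\mathrm{SL}_d(\mathbb R)$ have affine entries, with $N\le d^2$, and let $Q=[-1,1]^N$. Suppose*
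$$\sup_{\xi\in Q}\|g(\xi)w\|\ge\tfrac12\|w\|\qquad\text{for all }w\in\textstyle\bigwedge^l\mathbb R^d,\ 0<l<d.$$
*If $\operatorname{sys}\Lambda\ge\zeta$, where $0<\zeta\le1$, then $\operatorname{sys}(g(\xi)\Lambda)\ge c_0\zeta$ on at least half of $Q$.*

Indeed, by Minkowski's theorem each subgroup of rank $l$ has covolume at least $(c\zeta)^l$ at some $\xi\in Q$, with $c=c(d)$. Under this hypothesis, [K, Theorem 2.2] bounds the measure of $\{\xi\in Q:\operatorname{sys}(g(\xi)\Lambda)<\epsilon c\zeta\}$ by $C\epsilon^{\gamma}$, where $C,\gamma>0$ depend only on $d$.

### 3.2. The tree

Put $t_i=\alpha(i+\beta)^3$ and $T_i=3\alpha i^2$. Then $t_{i+l}=t_i+lT_i+O(i)$ for bounded real $l$. Set
$$c_r=h^*a_r-h_r\ \text{ if }a_r>0,\qquad c_r=0\ \text{ if }a_r=0,$$
$$A_i=\mathrm{diag}\big((e^{a_rt_i+c_rT_i})_r,\ (e^{-b_jt_i})_j\big)\in\mathrm{SL}_d(\mathbb R).$$
Define $\theta^{[i]}$ by $A_iu_\theta A_i^{-1}=u_{\theta^{[i]}}$, and put $|\theta|_i=\|\theta^{[i]}\|_\infty$. Thus
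$$\theta^{[i]}_{rj}=e^{\lambda_{rj}t_i+c_rT_i}\theta_{rj}.$$
For large $i$, both $|\theta|_i$ and $a_rt_i+c_rT_i$ are nondecreasing in $i$.

We write $x\lesssim y$ for $x\le e^{O(i)}y$. The constants depend only on $a,b,h,\alpha,\beta$, and not on the starting level $i_0$, which is chosen large at the end. Since $T_i\asymp i^2$, any gain $e^{cT_i}$ with $c>0$ beats these errors.

Put $\zeta_i=(c_0/2)^i$. A node of level $i\ge i_0$ carries a matrix $\theta_i$ and a vector $z_i=(\mathbf p_i,\mathbf q_i)\in\Lambda$. Let $\Delta_i[j,p]$ be the minor with columns $j,\dots,p$ and rows $\mathbf q_i,\mathbf q_{i-1},\dots,\mathbf q_{i-(p-j)}$, taken along the branch. We require
$$\mathbf p_i+\theta_i\mathbf q_i=0,\qquad \operatorname{sys}(A_iu_{\theta_i}\Lambda)\ge\zeta_i,\tag{5}$$
$$|q_{i,j}|\lesssim e^{b_jt_i},\qquad|\Delta_i[j,p]|\ge\exp\sum_{l=0}^{p-j}b_{j+l}t_{i-l}\quad(1\le j\le p\le n).\tag{6}$$

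As a function of $y=(e^{-b_jt_i}q_{i,j})_j$, the minor $\Delta_i[j,p]$ is linear. Its $y_j$-coefficient is $e^{b_jt_i}\Delta_{i-1}[j+1,p]$, where an empty minor equals $1$. So the lower bounds in (6) pass from level $i-1$ to level $i$ whenever $y$ is at distance at least $1$ from the kernels of these linear forms. To start, we choose auxiliary real vectors $\mathbf q_k$, $i_0-n<k<i_0$, by this rule, imposing (6) for the minors that are defined.

**Completing a node.** Suppose the earlier $\mathbf q_k$ are given, $\operatorname{sys}(A_iu_{\theta'}\Lambda)\ge2\zeta_i$, and $f\in\mathbb R^n$ is a unit vector. By Minkowski's second theorem, the covering radius of $A_iu_{\theta'}\Lambda$ is at most $M=C_d\zeta_i^{1-d}$, where $1\le M\lesssim1$.

Choose $y_0$ of norm $O(M)$ at distance at least $2M$ from $f^\perp$ and from each of the kernels above. Choose $z_i\in\Lambda$ so that $A_iu_{\theta'}z_i=(x,y)$ is within $M$ of $(0,y_0)$. Define $\theta_i$ by
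$$(\theta_i-\theta')^{[i]}=-\frac{xf^{\mathsf T}}{f\cdot y}.\tag{7}$$
This correction has operator norm at most $1$, so it reduces $\operatorname{sys}$ by a factor at most $2$. Hence (5) and (6) hold.

### 3.3. Perturbations that preserve the earlier vectors

Fix a node of level $i-1$. Put $T=T_i$ and $L=\max(n,\lceil1/b_n\rceil)$. For those $1\le l\le L$ for which $\mathbf q_{i-l}$ is defined, let
$$y_l=(e^{-b_jt_i}q_{i-l,j})_j,\qquad\text{so that}\quad|y_{l,j}|\lesssim e^{-lb_jT}.$$
For $J=\{j_1<\dots<j_k\}$ put $\mu(J)=\exp(-T\sum_l lb_{j_l})$. We use three facts.

* **(M1)** Every minor with columns $J$ and rows among the $y_l$ has absolute value $\lesssim\mu(J)$. This follows from the rearrangement inequality.
* **(M2)** If $J$ is an interval, the minor with rows $y_1,\dots,y_k$ has absolute value $\gtrsim\mu(J)$. This is (6).
* **(M3)** $\mu([j,p])/\mu([j+1,p])=e^{-(b_j+\dots+b_p)T}$.

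By (M2) there is a unique vector $f^j$ supported on $[j,n]$, with $f^j_j=1$, that is orthogonal to $y_1,\dots,y_{n-j}$. Cramer's rule gives, for $j'\ge j$,
$$|f^j_{j'}|\lesssim\exp\Big(-T\sum_{l=1}^{j'-j}l(b_{j+l-1}-b_{j+l})\Big)\le e^{-(b_j-b_{j'})T}.\tag{8}$$
For $n-j<l\le L$, the number $f^j\cdot y_l$ is, up to sign, a minor on $[j,n]$ divided by the minor of (M2) on $[j+1,n]$. So
$$|f^j\cdot y_l|\lesssim e^{-(b_j+\dots+b_n)T}.\tag{9}$$

Let $S=\{(r,j):\omega_{rj}>0\}$ and $Q=[-1,1]^S$. Let $F$ be the unitriangular matrix with rows $f^j$. Define
$$Z(\xi)_{rj}=\begin{cases}\xi_{rj}e^{\omega_{rj}T},&(r,j)\in S,\\0,&\text{otherwise,}\end{cases}\qquad\psi(\xi)^{[i]}=Z(\xi)F.$$
For $\xi\in2Q$, the matrix $\psi=\psi(\xi)$ and its rows $\psi_r$ satisfy
$$|\psi|_{i-1}\lesssim1,\qquad e^{a_rt_k+c_rT_k}|\psi_r\cdot\mathbf q_k|\lesssim e^{-h_rT_i}\quad(i_0\le k<i).\tag{10}$$

The first estimate follows from (8) and $\omega_{rj}\le\lambda_{rj}$. For the second, put $l=i-k$ and suppose first that $l\le L$. Only the $f^j$ with $n-j+1\le l$ contribute, and for $(r,j)\in S$ we have
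$$\omega_{rj}\le(n-j+1)a_r+b_j+\dots+b_n-h_r.$$
By (9), $|\psi_r^{[i]}\cdot y_l|\lesssim e^{(la_r-h_r)T}$, which is the required estimate. If $l>L$, the first estimate and (6) bound the expression in (10) by
$$\lesssim e^{-b_n(t_{i-1}-t_k)}\lesssim e^{-Lb_nT}\le e^{-h_rT}.$$

### 3.4. Nondivergence

Put $E_i=A_iA_{i-1}^{-1}$. Its entries are $e^{a_rT+O(i)}$ and $e^{-b_jT+O(i)}$, and the first $m$ are at least $1$. We have
$$A_iu_{\theta_{i-1}+\psi(\xi)}\Lambda=u_{Z(\xi)F}E_i\cdot A_{i-1}u_{\theta_{i-1}}\Lambda.$$
We verify the hypothesis of (QN) for $g(\xi)=u_{Z(\xi)F}E_i$.

Write $w=w_0+w_1$, where $w_0\in\bigwedge^l\mathbb R^m$ and $w_1$ is orthogonal to that space. If $\|w_0\|\ge\|w\|/2$, take $\xi=0$.

Otherwise $\|w_1\|\ge\|w\|/2$. Put $\hat F=\mathrm{diag}(I_m,F)$ and $F'=E_i^{-1}\hat FE_i$. By (8), these unitriangular matrices and their inverses have norm $\lesssim1$. They preserve the splitting of $\bigwedge^l\mathbb R^d$, and
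$$g(\xi)w=\hat F^{-1}u_{Z(\xi)}E_iw',\qquad w'=F'w.$$
Thus $w'$ has a coordinate of size $\gtrsim\|w\|$ indexed by a set $P=([m]\setminus R)\sqcup J$ with $J\ne\emptyset$. Since $l<d$, we have $(R,J)\ne(\emptyset,[n])$.

Take a matching $\mathcal M$ as in (4), and discard its pairs outside $S$. Obtain $P'$ from $P$ by replacing each matched column by its row. In the $P'$-coordinate of $u_ZE_iw'$, the coefficient of $\prod_{\mathcal M}Z_{rj}$ is exactly $\pm(E_iw')_P$. So the coefficient of $\prod_{\mathcal M}\xi_{rj}$ has size
$$\gtrsim\exp\Big(T\Big(1-a(R)-b(J)+\sum_{\mathcal M}\omega_{rj}\Big)\Big)\|w\|.$$
The supremum on $Q$ of a polynomial of bounded degree is at least a constant times each coefficient. By (4), the hypothesis of (QN) holds for large $i$.

Consequently, at least half of the parameters $\xi\in Q$ are *good*, meaning
$$\operatorname{sys}(A_iu_{\theta_{i-1}+\psi(\xi)}\Lambda)\ge c_0\zeta_{i-1}=2\zeta_i.$$

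**The root.** The same argument applies to $g(\xi)=A_{i_0}u_{\epsilon\xi}$ on $[-1,1]^{mn}$, for any fixed $\epsilon>0$. Here $F=I$, and since $\lambda_{rj}\ge\omega_{rj}$, the relevant coefficient is at least $e^{ct_{i_0}-O(T_{i_0})}\|w\|$ with $c>0$. For large $i_0$ we get $\theta'$ with $\|\theta'\|_\infty\le\epsilon$ and
$$\operatorname{sys}(A_{i_0}u_{\theta'}\Lambda)\ge c_0\min(1,\operatorname{sys}\Lambda)\ge2\zeta_{i_0}.$$
Completing $\theta'$, with any $f$, gives the root.

### 3.5. Children, and proofs of (a) and (b)

For good $\xi$, complete $\theta'=\theta_{i-1}+\psi(\xi)$ to a node, using $f=f^1/\|f^1\|$ in (7). Since $(r,1)\in S$ for all $r$, we have $\theta_i-\theta_{i-1}\in\psi(2Q)$. Thus (10) applies to every increment.

Along any branch, $\theta_i$ therefore converges to a matrix $\theta$. Summing (10) over later levels gives a constant $C_1>0$ such that
$$|\theta-\theta_i|_i\le e^{C_1i},\qquad e^{a_rt_i+c_rT_i}|(\mathbf p_i+\theta\mathbf q_i)_r|\lesssim e^{-h_rT_i}.\tag{11}$$

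To define the children, take a maximal family of good parameters for which the $Z(\xi)$ are $e^{C_2i}$-separated. Since $\|F^{-1}\|\lesssim1$, we can fix $C_2$ so that the resulting $\theta_i$ are $3e^{C_1i}$-separated in $|\cdot|_i$. By volume comparison, the number of children is
$$e^{(d-|h|)T_i+O(i)}.$$

The *cylinder* of a node is the set of limits of branches through it. By (11), distinct cylinders of level $i$ have $|\cdot|_i$-distance greater than $1$. Define $\nu$ by dividing the mass of each node equally among its children. A cylinder of level $i$ has mass
$$e^{-(d-|h|)t_i+O(i^2)}.\tag{12}$$
For small $\epsilon$ and large $i_0$, the support lies in the prescribed neighbourhood.

To prove (a), let $\sigma$ lie in a compact subset of $(0,h^*)$. By (6), the last $n$ coordinates of $g_{t_{i+\sigma}}u_\theta z_i$ are $\lesssim e^{-\sigma b_nT_i}$. By (11), its $r$-th coordinate is $\lesssim e^{(\sigma a_r-c_r-h_r)T_i}$. The coefficient of $T_i$ is $(\sigma-h^*)a_r$ if $a_r>0$, and $-h_r$ otherwise. Both are negative, and $z_i\ne0$.

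To prove (b), choose $i$ with $t_i=t-O(t^{2/3})$ and $b_n(t-t_i)\ge(1+\max|c_r|)T_i$. The box has $|\cdot|_i$-diameter less than $1$, so it meets at most one cylinder of level $i$. Now apply (12).

### 3.6. Proof of (c)

Let $B$ be a ball of radius $e^{-t}$. Let $i_1=O(t^{1/3})$ be the first level with $b_nt_{i_1}\ge t$. For $i\le i_1$ put
$$p_r=\#\{j:\lambda_{rj}t_i\ge t\},\qquad H_r(i)=\sum_{j\le p_r}\lambda_{rj}.$$
Call $i$ *exceptional* if $i\le i_0+n$, or if $0<t-\lambda_{rj}t_i<(2+\max|c_r|)T_i$ for some $r,j$. There are $O(1)$ exceptional levels. Together they contribute a factor $e^{o(t)}$ to any count of cylinders.

**Claim.** *If $i$ is not exceptional, a node of level $i-1$ has*
$$\lesssim\exp\Big(T_i\sum_r(H_r(i)-h_r)^+\Big)$$
*children whose cylinders meet $B$.*

Choose one point of $B$ in each such cylinder. Let $\theta,\theta'$ be two of these points, and let $\varphi$ be row $r$ of $(\theta-\theta')^{[i]}$. Write $p=p_r$ and $T=T_i$. By (11), applied to the common ancestors,
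$$|\varphi_j|\lesssim e^{\lambda_{rj}T},\qquad|\varphi\cdot y_l|\lesssim e^{(la_r-h_r)T}\quad(1\le l\le n).\tag{13}$$
For $j>p$ we have $|\varphi_j|\le e^{-T}$, because both points lie in $B$ and $i$ is not exceptional. So (13) remains true when $\varphi$ is truncated to its first $p$ coordinates.

Fix $j\le p$. Use the relations with $1\le l\le p-j+1$ to solve for $\varphi_j$ by Cramer's rule on the columns $[j,p]$. By (M1) and (M2), an earlier coordinate $\varphi_{j'}$, $j'<j$, enters with coefficient
$$\lesssim\mu(\{j'\}\cup[j+1,p])/\mu([j,p])\le1.$$
By (M1)–(M3), each truncated scalar product enters with coefficient $\lesssim e^{(b_j+\dots+b_p)T}$. Hence
$$|\varphi_j|\lesssim\sum_{j'<j}|\varphi_{j'}|+e^{(\lambda_{rj}+\dots+\lambda_{rp}-h_r)T}.\tag{14}$$

Each chosen point is determined by the integer parts of the entries of $\theta^{[i]}$. Reveal these from left to right in each row. For $j\le p$, by (13) and (14), the $j$-th entry has
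$$\lesssim\exp\big(T\min\{\lambda_{rj},(\lambda_{rj}+\dots+\lambda_{rp}-h_r)^+\}\big)$$
possible integer parts, given the earlier ones. For $j>p$ it has at most two. The minima sum to $(H_r(i)-h_r)^+$, which proves the claim.

Combine the claim with (12) and the identity $(H-h)^++h=H+(h-H)^+$. This gives
$$\log\nu(B)\le-\sum_{i\le i_1}T_i\Big(d-\sum_rH_r(i)\Big)+\sum_r\sum_{i\le i_1}T_i\,(h_r-H_r(i))^++o(t).$$
These are Riemann sums in the variable $t_i/t$. The first equals $\sum_{r,j}\lambda_{rj}(t/\lambda_{rj})+o(t)=mnt+o(t)$. By (1), the second equals $t\sum_r\kappa_r(h_r)+o(t)$. This proves (c), and with it Proposition 5. ∎

## 4. The lower bounds

We use Marstrand's slicing theorem [KM, Lemma 1.4]: if the slices of a set over almost every point of a ball in $\mathbb R^N$ have dimension at least $\sigma$, then the set has dimension at least $N+\sigma$.

Let $U$ be the product of the groups $\{u_\theta\}$. By slicing and Fubini's theorem, it suffices to show that the set in question has codimension at most $\kappa(\delta)$ in arbitrarily small pieces of the orbit $Ux$ around $x$, for almost every $x$. This also gives the statement for open subsets.

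**Optimal budgets.** Normalize each factor as in (2). Consider an element of $\mathcal R_k$ that is not one of the $\lambda_{rj}$ with $a_r>0$. There are two possibilities.

* It is at most some $a_r>0$. Then it is smaller than $\lambda_{r1},\dots,\lambda_{rn}$, whose sum exceeds $1$.
* It is at most some $b_j$. Then it is smaller than all $\lambda_{rj}$ with $a_r>0$, whose sum again exceeds $1$.

Such elements are not used in $\kappa(\delta)$ for $\delta\le1$. Grouping a minimizer in (1) by rows gives numbers $h^0_{k,r}\ge0$, vanishing when $a_{k,r}=0$, with
$$\sum_{k,r}h^0_{k,r}=\delta,\qquad\sum_{k,r}\kappa_{k,r}(h^0_{k,r})=\kappa(\delta).$$
By Proposition 5(c) and the mass distribution principle, any set of full measure for a product $\bigotimes\nu_k$ has dimension at least
$$\dim U-\sum_{k,r}\kappa_{k,r}(h_{k,r}).$$
This tends to $\dim U-\kappa(\delta)$ as $h\to h^0$. It remains to choose suitable $h$ arbitrarily near $h^0$.

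**The case $s\ge2$.** First perturb $h^0$ so that all entries with $a_{k,r}>0$ are positive, keeping their total equal to $\delta$. Then add a much smaller positive number to every entry. We obtain positive budgets $h_k$ with
$$\sum_kh_k^*>\delta,\qquad\sum_{k\ne j}|h_k|<\delta\quad\text{for every }j.\tag{15}$$
In particular $|h_k|<1$, so each $h_k$ is admissible by Lemma 4.

Choose $\beta_k$ so that the intervals $(\beta_k,\beta_k+h_k^*)$ cover $[0,\delta]$. Apply Proposition 5 in the $k$-th factor with $\alpha=\Xi_k$ and $\beta=\beta_k$. By (a), every point in the support of $\bigotimes\nu_k$ gives a trajectory that tends to infinity along the times $t$ with $t^{1/3}\in[0,\delta]+\mathbb Z$. These times have density $\delta$. So the point lies in $D_\delta$, and in $D$ if $\delta=1$.

We now check that almost all these points are essential. Work in one factor, with $K$ from Lemma 3. By that lemma, invariance of Haar measure and Borel–Cantelli, almost every $\Lambda$ satisfies
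$$\int_{\|\theta\|_\infty\le2}e^{(1-\varepsilon)\tau_K(u_\theta\Lambda,N)}\,d\theta\le e^{2\varepsilon N}$$
for all large integers $N$.

Put $K'=\{u_\theta:\|\theta\|_\infty\le1\}K$, and tile the matrix space by boxes with sides $e^{-\lambda_{rj}N}$. If $\tau_{K'}(u_\theta\Lambda,N)\ge\tau N$ at one point of a box, then $\tau_K\ge\tau N$ throughout that box. So at most $e^{(d-(1-\varepsilon)\tau+2\varepsilon)N}$ such boxes meet the unit cube. By Proposition 5(b) and Borel–Cantelli, $\nu$-almost every $\theta$ satisfies
$$\limsup_{t\to\infty}\frac{\tau_{K'}(u_\theta\Lambda,t)}t\le\frac{|h|+3\varepsilon}{1-\varepsilon}.$$

Take $\varepsilon$ small and use (15). After deleting any factor, the trajectory is outside a fixed compact set for a set of times of upper density less than $\delta$. Hence almost every constructed point lies in $D^e_\delta$, and in $D^e$ if $\delta=1$.

**The case $s=1$, $\delta<1$.** Choose a positive budget near $h^0$ with $\delta<h^*\le|h|<1$. Lemma 4 and Proposition 5(a) give points of $D_\delta$.

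**The case $s=1$, $\delta=1$.** Suppose at least two $a_r$ are positive. Perturb $h^0$ to a budget $h^1\ne a$ with $|h^1|=1$, supported on the rows with $a_r>0$. It is admissible by Lemma 4. Admissibility is open, so adding a small positive number to all entries gives an admissible $h$ with $h^*>1$. In Proposition 5(a) we can then take $I+\mathbb Z=\mathbb R$, and the constructed trajectories diverge.

Passing to dual lattices replaces $\eta$ by $-\eta$ and preserves $\mathcal R$. This handles flows with at least two negative exponents. When all $a_r>0$, duality takes $u_\theta$ to $u_{-\theta^{\mathsf T}}$ after a permutation of coordinates. Since Proposition 5 holds for every lattice, Theorem 2 follows.

For Theorem 1, one flow remains.

## 5. The flow $\mathrm{diag}(e^t,1,\dots,1,e^{-t})$

Here $m=d-1\ge2$, $n=1$, $\mathcal R=\{2,1,\dots,1\}$ and $\kappa(1)=1/2$. We run the construction in the full expanding group $H$, which has dimension $2m-1$. Its elements are
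$$u(\theta,\varphi):(x_1,x',y)\mapsto(x_1+\varphi\cdot x'+\theta_1y,\ x'+\theta'y,\ y),$$
where $\theta=(\theta_1,\theta')\in\mathbb R^m$ and $\varphi\in\mathbb R^{m-1}$. Lebesgue measure is Haar measure, and
$$u(\theta,\varphi)\,u(\tilde\theta,\tilde\varphi)=u\big(\theta+\tilde\theta+(\varphi\cdot\tilde\theta')e_1,\ \varphi+\tilde\varphi\big).\tag{16}$$

Fix a small $\varepsilon>0$ and put
$$c_1=(m-1)\varepsilon,\qquad h_1=1-\varepsilon/2,\qquad\omega_1=1+\varepsilon/2,$$
$$c_r=-\varepsilon,\qquad h_r=2\varepsilon,\qquad\omega_r=1-2\varepsilon\qquad(2\le r\le m).$$
Define $A_i$ as in §3.2 with these $c_r$ and with $t_i=i^3$. A node now carries $u_i\in H$ and $z_i\in\Lambda$ such that
$$\operatorname{sys}(A_iu_i\Lambda)\ge\zeta_i,\qquad A_iu_iz_i=(0,y),\quad 0<|y|\lesssim1.$$
With $T=T_i$, the candidates for children of $u_{i-1}$ are
$$A_i^{-1}u(Z,\Phi)A_i\,u_{i-1},\qquad|Z_r|\le e^{\omega_rT},\quad\|\Phi\|_\infty\le e^T.$$

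**Nondivergence.** We check the hypothesis of (QN) for $u(Z,\Phi)E_i$. Let $P\subset\{1,\dots,d\}$ index a largest coordinate of $w$. As in §3.4, we find a coefficient with an exponential gain, up to $e^{O(i)}$:

* If $1\in P$ and $d\notin P$, the constant term gains $e^T$.
* If $1\notin P$ and $d\in P$, the term in $Z_1$ gains $e^{(\omega_1-1)T}$.
* If $1,d\in P$, the term in $Z_r$, for some $r\notin P$, gains $e^{\omega_rT}$.
* If $1,d\notin P$, the term in the entry of $\Phi$ indexed by some $r\in P$ gains $e^T$.

So at least half of the candidates are good. The same four cases, applied to $A_{i_0}u$ with $u$ near the identity, give the root.

Choose a maximal family of good elements $v=u(Z,\Phi)$ such that $\|v\tilde v^{-1}\|>e^{C_2i}$ for distinct members. By Haar measure comparison, their number is $e^{WT+O(i)}$, where
$$W=\omega_1+(m-1)(2-2\varepsilon).$$
Complete each to a node by (7), which changes $Z$ by at most $1$. Define $\nu$ by equal division of mass.

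**Divergence.** Conjugate the increment of level $i>k$ by $A_k$. Its entries satisfy $|\theta_r|\lesssim e^{-h_rT_i}$. Moreover $\|\varphi\|\lesssim1$ if $i=k+1$, and $\|\varphi\|\lesssim e^{-T_i}$ if $i>k+1$. Later increments multiply on the left, so the cross terms in (16) involve only the $\varphi$ of levels $i>k+1$. Since $h_1<1$, the limit $u$ of a branch satisfies
$$A_kuu_k^{-1}A_k^{-1}=u(\theta,\varphi),\qquad|\theta_r|\le e^{-h_rT_k+O(k)},\quad\|\varphi\|\le e^{O(k)}.\tag{17}$$
The constants do not depend on $C_2$.

We have $c_r+h_r=\varepsilon$ for $r\ge2$. As in §3.5, $g_{t_{k+\sigma}}uz_k\to0$ uniformly for $\sigma$ in compact subsets of $(0,c_1+h_1)$. Since $c_1+h_1>1$, the trajectory of $u\Lambda$ diverges.

**Dimension.** Let $B$ be a ball of radius $e^{-t}$ and $C$ a large constant. We count the children of a given node whose cylinders meet $B$.

If $2t_i\le t-CT_i$, then $A_iu\tilde u^{-1}A_i^{-1}$ is bounded for $u,\tilde u\in B$. By (17), at most one child meets $B$, provided $C_2$ is large.

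If $t_i\le t-CT_i$, use the homomorphism $u(\theta,\varphi)\mapsto(\theta',\varphi)$. By (17), the parameters $(Z_2,\dots,Z_m,\Phi)$ of the children meeting $B$ lie in a ball of radius $\lesssim1$. For a fixed small identity neighbourhood $V$, the sets $Vu(Z,\Phi)$ are disjoint. By (16) and $\omega_r\le\omega_1$, their union has measure $\lesssim e^{\omega_1T_i}$. So there are $\lesssim e^{\omega_1T_i}$ such children.

Counting up to the last level with $t_i\le t-CT_i$ gives
$$\nu(B)\le\exp\big(-Wt+\omega_1t/2+o(t)\big).$$
As $\varepsilon\to0$,
$$W-\omega_1/2\longrightarrow2(m-1)+\tfrac12=\dim H-\tfrac12.$$
This holds near every point of every $H$-orbit. Slicing completes the proof of Theorem 1. ∎
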